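\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\PP}{\mathbb P^2}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fu}{\mathfrak u}
\newcommand{\rH}{\mathrm H}
\newcommand{\RG}{R\Gamma}
\newcommand{\SD}{\mathrm D}
\newcommand{\ot}{\otimes}
\newcommand{\cEnd}{\mathcal End\,}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ev}{ev}

\title{Strange duality on the projective plane over the integers}
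\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} {\small Let $c$ and $u$ be orthogonal classes in the Grothendieck algebra of the projective plane, with $c$ of positive rank and $u$ of rank zero. Le Potier conjectured that over $\CC$ the spaces of sections of the determinant bundles on the two moduli spaces of semistable sheaves are dual to each other. We prove this duality over $\ZZ$, for all such classes. The two spaces of sections are dual lattices, and their formation commutes with base change. The conjecture therefore holds over every field. The proof uses a Frobenius splitting of the moduli space of one-dimensional sheaves, together with semi-invariants of quivers.}

\section{Introduction}

The purpose of this article is to prove Le Potier's strange duality for $\PP$ in every characteristic. We write a class in $K(\PP)$ as a triple $(r,c_1,\chi)$. Let $c$ be a class of rank $r>0$, and let $u=(0,d,\chi)$ with $d>0$ and $\chi(c\cdot u)=0$. Let $\fM_c$ and $\fM_u$ be the stacks over $\ZZ$ of Gieseker semistable sheaves of these classes. They carry determinant line bundles $\cD_u$ and $\cD_c$. The bundle $\cD_u\boxtimes\cD_c$ has a canonical section $\sigma$, which vanishes at the pairs $(F,G)$ with $\rH^0(F\ot G)\neq0$. It defines the strange duality morphism
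$$\SD_{c,u}:\rH^0(\fM_u,\cD_c)^*\longrightarrow\rH^0(\fM_c,\cD_u).$$
Over $\CC$ the bundles descend to the coarse moduli spaces, with the same sections, and this is the morphism studied by Danila \cite{Dan}.

\medskip\noindent{\bf Conjecture} (Le Potier, see \cite{Dan}). {\it Over $\CC$, the morphism $\SD_{c,u}$ is bijective whenever $\fM_c$ is non-empty.}\medskip

Danila proved it for $r=2$, $c_1=0$, $c_2\le5$ and $d\le3$. Abe obtained further cases, in rank two \cite{Abe1} and for moduli spaces of height zero \cite{Abe2}. For $c_1=0$ and any rank, Yuan \cite{Yua} proved that $\SD_{c,u}$ is surjective, and that it is bijective if $d\le3$ or $c_2\le r+1$. All these results are over $\CC$. Our main result is the following.

\begin{theorem}\label{main}
Suppose that a semistable sheaf of class $c$ exists over some field.

i) The $\ZZ$-modules $\rH^0(\fM_c,\cD_u)$ and $\rH^0(\fM_u,\cD_c)$ are free of finite rank, and their formation commutes with arbitrary base change.

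ii) The morphism $\SD_{c,u}$ is an isomorphism of $\ZZ$-modules.

\noindent In particular, strange duality holds over every field.
\end{theorem}

In Section~\ref{s2} we construct the morphism and reduce the theorem to positive characteristic. In Section~\ref{s3} we introduce two sheaves $G_1,G_2$, orthogonal to $c$ and supported on a triangle of lines.

In Section~\ref{s4} we prove that every section of $\cD_c$ extends along the map $G\mapsto G\oplus G_\kappa$. A Frobenius power of the section extends by invariant theory, and a Frobenius splitting then gives the section itself, by the method of Mehta and Ramanathan \cite{MR}. Splittings of moduli spaces of sheaves on Poisson surfaces in odd characteristic have been studied by Peng \cite{Pen}. We do not use his results.

In Sections~\ref{s5} and \ref{s6} we deduce that $\SD_{c,u}$ is injective and surjective. The extension property allows us to work on the open set where $\sigma(\cdot,G_\kappa)\ne0$, and there the scheme of Beilinson complexes of class $c$ is a normal complete intersection. The idea of applying the Derksen--Weyman theorem to strange duality is due to Yuan \cite{Yua}. We also obtain:

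\begin{cor}\label{cor}
Over an algebraically closed field, $\rH^0(\fM_c,\cD_u)$ is spanned by the sections $\sigma(\cdot,G)$, and $\rH^0(\fM_u,\cD_c)$ by the sections $\sigma(F,\cdot)$. Their common dimension is independent of the characteristic. If $c_1=0$, $c_2=n$ and $d\le2$, then $\rH^0(\fM_c,\cD_u)$ is the $n$-th divided power of $\rH^0(\PP,\cO(d))$.
\end{cor}

We do not treat the variant of the conjecture in which both classes have positive rank.

\section{The strange duality morphism}\label{s2}

\subsection{Numerical invariants}

Tensor products and restrictions of complexes are derived. A complex is \emph{acyclic} if its hypercohomology vanishes. Put $\Pi(t)=(t+1)(t+2)/2$. For classes of ranks $r,r'>0$, slopes $\mu,\mu'$ and discriminants $\Delta,\Delta'$, Riemann--Roch gives
\begin{equation}\label{RR}
\chi(c\cdot c')=rr'\bigl(\Pi(\mu+\mu')-\Delta-\Delta'\bigr),\qquad \chi\bigl(c\cdot(0,d,\chi)\bigr)=r(d\mu+\chi).
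\end{equation}
A slope-stable sheaf $F$ has $\chi(F,F)\le1$, hence $\Delta\ge0$, in any characteristic.

After twisting $c$ and $u$ by opposite line bundles, we assume $-1<\mu\le0$, where $\mu$ is the slope of $c$. Write $\mu=-b/e$ in lowest terms, with $0\le b<e$. Then $u=m\fu$ for some $m\geq 1$, where $\fu=(0,e,b)$.

\subsection{Moduli stacks}\label{stacks}

We use three standard facts.

(a) For $v=c$ or $u$, the stack $\fM_v$ is smooth over $\ZZ$, because $\Ext^2(F,F)=0$ for semistable $F$. It has a projective GIT quotient over $\ZZ$, and the sections of a coherent sheaf on it form a finitely generated module \cite{Lan,Ses}. Its complex fibre is irreducible if non-empty \cite{DLP,LeP}. By smoothness, properness and Zariski's connectedness theorem, if one geometric fibre is non-empty then all are non-empty and irreducible. Regular functions on these fibres are constant.

(b) Let $F_1,\dots,F_s$ be the Harder--Narasimhan factors of a torsion-free sheaf $F$, with $F_1\subset F$. Then $\Ext^2(F_j,F_i)=0$ for $i\le j$. So the stack of Harder--Narasimhan filtrations of this type is smooth over $\ZZ$, of relative dimension $-\chi(F,F)+\sum_{i<j}\chi(F_i,F_j)$.

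(c) If a perfect complex $E$ has $\Ext^2(E,E(-1))=0$, then $\Ext^1(E,E)\to\Ext^1_l(E|_l,E|_l)$ is surjective for every line $l$. Suppose that $E$ is moreover a pure sheaf of positive dimension. The Koszul resolution of the ideal of a point $x$ gives $\Ext^2(E,E\ot I_x)=0$. Hence $\Ext^1(E,E)$ surjects onto $\Hom(\Tor_1(E,k_x),E/I_xE)$. So, for $v$ of rank $r\ge0$, the sheaves with $\dim\Tor_1(E,k_x)\ge t$ for some $x$ have codimension at least $t(t+r)-2$ in $\fM_v$.

\subsection{Construction, and reduction to positive characteristic}

Let $\mathcal F$ and $\mathcal G$ be the universal sheaves. We put $\cD_u=\det\RG(\mathcal F\ot u)^{-1}$ and $\cD_c=\det\RG(\mathcal G\ot c)^{-1}$. Beilinson's resolution of the diagonal identifies $\det\RG(\mathcal F\ot\mathcal G)^{-1}$ with $\cD_u\boxtimes\cD_c$ over $\ZZ$. A torsion-free sheaf and a pure one-dimensional sheaf have no higher Tor sheaves. So $\RG(\mathcal F\ot\mathcal G)$ is locally a square matrix in degrees $0$ and $1$, and $\sigma$ is its determinant. By flat base change,
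$$\sigma\in\rH^0(\fM_c,\cD_u)\ot_\ZZ\rH^0(\fM_u,\cD_c),$$
both factors being free of finite rank by (a).

\begin{prop}\label{red}
Theorem~\ref{main} holds if the strange duality morphism over $\overline{\mathbb F}_p$ is bijective for every prime $p$.
\end{prop}

\begin{proof}
The reduction modulo $p$ of each of the two lattices injects into the corresponding space of sections over $\mathbb F_p$. The cokernel is the $p$-torsion of $\rH^1$. The reduction of $\sigma$ is a non-degenerate tensor which lies in the tensor product of these two subspaces, so the subspaces are the whole spaces. Thus $\SD_{c,u}$ is bijective modulo every prime, hence bijective. Also the groups $\rH^1$ are torsion-free, and the universal coefficient theorem gives the assertion on base change.
\end{proof}

\emph{From now on we work over $k=\overline{\mathbb F}_p$.} The letter $q$ denotes a power of $p$. We write $f_G\in S_d=\rH^0(\cO(d))$ for the equation of the Fitting support of $G$, and $\pi:\fM_u\to|\cO(d)|$ for the support morphism. It is smooth at the sheaves that are line bundles on their support.

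\begin{prop}\label{easy}
The morphism $\SD_{c,u}$ is bijective if $r=1$ or $c=r[\cO]$.
\end{prop}

\begin{proof}
Here $u=(0,d,0)$. Let $\theta=\sigma(\cO,\cdot)$, a section of $\Theta=\cD_{[\cO]}$.

The sheaves with $\theta\ne0$ are the cokernels of the injective maps $\cO(-2)^d\to\cO(-1)^d$, and the non-injective maps have codimension at least $2$. If $s$ is a section of $\Theta^r$, then $s/\theta^r$ is therefore a polynomial invariant under scaling, hence a constant. This settles the case $c=r[\cO]$, where $\fM_c=B\GL_r$.

For $r=1$ and $c_2=n$ we argue as in \cite{Dan}. We have $\cD_c=\Theta\ot\pi^*\cO(n)$, and $\sigma(I_Z,G)=\theta(G)\prod_{x\in Z}f_G(x)$ for reduced $Z$. The theta bundle of a Jacobian has only one section, so every section of $\cD_c$ is $\theta\cdot\pi^*g$ with $g$ rational. Every integral curve and every pair of distinct lines carries an acyclic line bundle. Hence $g$ has no poles, and $\rH^0(\fM_u,\cD_c)=\mathrm{Sym}^n(S_d^*)$. On the other side, pulling back to the complement of the diagonals in $(\PP)^n$ embeds $\rH^0(\fM_c,\cD_u)$ in the symmetric tensors of $S_d^{\ot n}$. The composite of $\SD_{c,u}$ with this embedding is the canonical isomorphism of $\mathrm{Sym}^n(S_d^*)^*$ with the symmetric tensors.
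\end{proof}

\emph{We assume henceforth that $r\ge2$ and $c\ne r[\cO]$.} Then $\chi(c(-1))<0$ by \eqref{RR}. We fix $j\ge0$ with $\chi(c(j-1))<0\le\chi(c(j))$. We call $c$ \emph{minimal} if no semistable sheaf of slope $\mu$ has smaller discriminant than $c$.

\section{Preliminaries: general sheaves, chains and quivers}\label{s3}

\subsection{General sheaves}

We call $F$ \emph{good} if it is a semistable vector bundle, its class is a multiple of $c$, and $\rH^0(F(j-1))=\rH^1(F(j))=0$. By semistability and Castelnuovo--Mumford regularity, $\RG(F(i))$ then lies in degree $1$ for $i=j-2,j-1$, and in degree $0$ for $i\ge j$.

\begin{lemma}\label{good}
A general $F\in\fM_c$ is good.
\end{lemma}

\begin{proof}
Over $\CC$ this follows from \cite{GH}, and Beilinson's theorem then gives a resolution
$$0\to\cO(-2)^{n_1}\oplus\cO(-1)^{n_2}\to\cO(-1)^{n_3}\oplus\cO^{n_4}\to F(j)\to0 .$$
Over $k$, a general map of this shape defines a vector bundle $F$, since $r\geq 2$. It has the required vanishing and satisfies $\Ext^2(F,F(-1))=0$. These properties persist for a general deformation $F'$ of $F$, whose Harder--Narasimhan stratum has the full dimension $-\chi(c,c)$. By \ref{stacks}(b), $F'$ lifts to characteristic zero within a stratum of the same type and dimension. Over $\CC$, the stack of torsion-free sheaves of class $c$ with $\Ext^2(F,F(-1))=0$ is irreducible \cite{HiL} and contains $\fM_c$. So $F'$ is semistable.
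\end{proof}

\subsection{The sheaves $G_1$ and $G_2$}

Let $C$ be the coordinate triangle, with sides $l_\lambda$, $\lambda\in\ZZ/3$. Let $\Gamma=\Gamma_1\cup\dots\cup\Gamma_e$ be a chain of projective lines. For $\kappa=1,2$, let $\nu_\kappa:\Gamma\to C$ map $\Gamma_i$ isomorphically onto $l_{i+\kappa}$. Exactly $e+1$ points of $\Gamma$ lie over the vertices. Let $\cL$ be the line bundle on $\Gamma$ whose degree on $\Gamma_1\cup\dots\cup\Gamma_i$ is $-\lfloor i\mu\rfloor-1$ for $1\le i\le e$. We put
$$G_\kappa=\nu_{\kappa*}\cL .$$
These are pure sheaves of class $\fu$. They are not isomorphic: their Fitting supports differ if $3\nmid e$, and their fibre dimensions at the vertices differ if $3\mid e$.

\begin{lemma}\label{chain}
Let $F$ be a general semistable sheaf of some class of rank $r'>0$ and slope $\mu'$. Then $\rH^0(F\ot G_\kappa)=0$ if $\mu'\le\mu$, and $\rH^1(F\ot G_\kappa)=0$ if $\mu'\ge\mu$.
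\end{lemma}

\begin{proof}
We first find a bundle on $C$, of rank $r'$ and of degree $r'\mu'$ on each side, with this vanishing. Take a copy of $l_\lambda$ for each $(s,\lambda)\in\ZZ/r'\times\ZZ/3$, and glue the copy $(s,\lambda)$ to the copy $(s+1,\lambda+1)$. This is an \'etale cover of $C$. Push forward a line bundle of degree $\lfloor s\mu'\rfloor-\lfloor(s-1)\mu'\rfloor$ on the copy $(s,\lambda)$. The pull-back of the result to $\Gamma$ is a sum of line bundles $\cL'$, each of degree $\lfloor n\mu'\rfloor$ or $\lceil n\mu'\rceil$ on any subchain $\Gamma'$ with $n$ components.

The degree of $\cL$ on $\Gamma'$ is $-\lfloor n\mu\rfloor-1$ if $\Gamma'\supset\Gamma_1$. It is $-\lceil n\mu\rceil$ if $\Gamma'$ contains $\Gamma_e$ but not $\Gamma_1$. Otherwise it is $-\lfloor n\mu\rfloor$ or $-\lceil n\mu\rceil$. If $\mu'\le\mu$, the degree of $\cL'\ot\cL$ on each $\Gamma'$ is therefore less than the number of nodes joining $\Gamma'$ to the rest of $\Gamma$. So $\Gamma'$ cannot be a connected component of the support of a section, and $\rH^0=0$. If $\mu'\ge\mu$, all these degrees are at least $-1$, and the same argument for the Serre dual gives $\rH^1=0$.

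The stack of bundles on $C$ of given rank and degrees is irreducible. So the vanishing holds on a dense open substack. This substack is invariant under $\mathrm{Pic}^0(C)=\mathbb G_m$, whose elements become trivial on $\Gamma$. It is therefore dense among the bundles with any fixed determinant.

By semicontinuity and passage to Jordan--H\"older factors, it is enough to deform a stable sheaf $F$ to one with the vanishing. After a projective transformation, $F$ is locally free along $C$. Since $\Ext^2(F,F)=0$ and $\Ext^2(F,F(-3))=k$, the image of $\Ext^1(F,F)$ in $\rH^1(\cEnd F|_C)$ is a hyperplane. It is the kernel of the trace, because $\det F$ does not deform. So restriction to $C$ is a smooth map to the stack of bundles with fixed determinant, and the lemma follows.
\end{proof}

If $F$ is a vector bundle and $F\ot G$ is acyclic, then $\chi(F\ot G')\le0$ for every subsheaf $G'$ of the one-dimensional sheaf $G$, so $G$ is semistable. Thus $G_\kappa$ is semistable. It is stable because $\fu$ is primitive.

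\subsection{Quivers}\label{quiv}

Let $Q$ be a quiver without oriented cycles. Let $P,P'$ be formal sums of vertices, and let $\varphi:P\to P'$ be a matrix of linear combinations of paths. A representation $V$ gives a linear map $V(\varphi):V(P)\to V(P')$. When this map is square we put $\theta_\varphi(V)=\det V(\varphi)$. If $\varphi$ is the canonical projective resolution of a representation $V'$, this is Schofield's determinant $\delta(V',V)$. The following theorem holds in every characteristic.

\begin{theorem}[\cite{DW,DZ}]\label{DW}
i) Suppose $\dim V(P)=\dim V(P')$ for $V\in\Rep(Q,\alpha)$. The semi-invariants on $\Rep(Q,\alpha)$ of weight $\det V(P')\ot\det V(P)^{-1}$ are spanned by the $\theta_\varphi$ with $\varphi:P\to P'$.

ii) Suppose the Euler form vanishes on $(\beta,\alpha)$. The functions $\delta(\cdot,V)$, for $V\in\Rep(Q,\alpha)$, span the semi-invariants of their weight on $\Rep(Q,\beta)$.
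\end{theorem}

The usual form of (i) allows all pairs $P,P'$ of the given weight. One pair suffices, because common summands cancel in a general $\varphi$. We may also restrict $\varphi$ to any dense open set.

A \emph{triad} is a full strong exceptional collection $(P_0,P_1,P_2)$ of vector bundles. We call $W\in D^b(\PP)$ a \emph{module} for the triad if each $\RG(P_i\ot W)$ lies in degree $1$. By tilting, $W\mapsto(V_i=\rH^1(P_i\ot W))_i$ identifies these objects with the modules over $\mathrm{End}(\bigoplus P_i)$, and it preserves Ext groups. The simple modules are $\Sigma_0[1]$, $\Sigma_1$ and $\Sigma_2[-1]$, where
$$\Sigma_0=P_0^\vee(-3),\qquad \Sigma_1^\vee=\mathrm{coker}\bigl(P_1\to\Hom(P_1,P_2)^*\ot P_2\bigr),\qquad \Sigma_2=P_2^\vee$$
are vector bundles.

Minimal projective resolutions give the following criterion. An object $E$ is the cone of a map $\varphi:P\to P'$ between sums of the $P_i$ if and only if the three complexes $\RG(E\ot\Sigma_i)[1-i]$ lie in degrees $0$ and $1$. Their dimensions in these degrees are the multiplicities of $P_i$ in a minimal $P$ and $P'$. For a module $W$, the complex $\RG(E\ot W)$ is then $V(\varphi)$, so its determinant is $\theta_\varphi(V)$.

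The \emph{standard triad} is $(\cO(-2),\Omega^1,\cO(-1))$. Its modules are the complexes
$$V_0\ot\cO(-1)\to V_1\ot\cO\to V_2\ot\cO(1)$$
in degrees $-1,0,1$. From now on $Q$ is its quiver, with three arrows $0\to1$ and three arrows $1\to2$. The modules are the representations of $Q$ that satisfy six quadratic relations.

\section{The moduli spaces $\fM_{m\fu}$}\label{s4}

Put $H_m=\rH^0(\fM_{m\fu},\cD_c)$, with $H_0=k$ and $H_{-1}=0$. We trivialize the fibre of $\cD_c$ at $G_\kappa$. Pull-back by $G\mapsto G\oplus G_\kappa$ then defines maps $\rho_\kappa:H_{m+1}\to H_m$, and similarly for the powers of $\cD_c$. The maps $\rho_1$ and $\rho_2$ commute. The aim of this section is to prove:

\begin{prop}\label{ext}
Let $m\ge0$.

i) The maps $\rho_\kappa:H_{m+1}\to H_m$ are surjective.

ii) If $c$ is not minimal, $\rho_2$ maps $H_{m+1}\cap\ker\rho_1$ onto $H_m\cap\ker\rho_1$.
\end{prop}

Put $d=(m+1)e$. Let $N$ be the algebraic space of simple semistable sheaves of class $(m+1)\fu$. It is smooth of dimension $d^2+1$. Let $N^\circ\subset N$ be the locus of line bundles on plane curves. By \ref{stacks}(c) with $t=2$, the other sheaves have codimension at least $2$ in $\fM_{(m+1)\fu}$. So the powers of $\cD_c$ have the same sections on $N$ as on the stack.

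If $m=0$, let $Z_\kappa\subset N$ be the point $G_\kappa$. If $m>0$, let $Z_\kappa$ be the closure of the set of non-split extensions
\begin{equation}\label{Z}
0\to G_\kappa\to\widetilde G\to G\to0,
\end{equation}
where $G\in\fM_{m\fu}$ is a line bundle on a smooth curve not contained in $C$. These extensions are simple. They form a bundle with fibre $\mathbb P^{me^2-1}$ over a base of dimension $m^2e^2+1$. As $\Hom(G_\kappa,G)=0$, the map from this bundle to $N$ is injective and unramified, hence birational onto $Z_\kappa$. In both cases
\begin{equation}\label{codim}
\mathrm{codim}\,Z_\kappa=de+1 .
\end{equation}
Proposition~\ref{ext} follows from the next two statements.

\begin{prop}\label{split}
The space $N$ has a Frobenius splitting compatible with $Z_1$ and $Z_2$.
\end{prop}

\begin{prop}\label{power}
Let $s\in H_m$. The following hold for $q$ large enough.

i) The section $s^q$ is a linear combination of sections $\sigma(F,\cdot)$ with $F\in\fM_{qc}$.

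ii) There is a section $\tilde s$ of $\cD_c^q$ on $\fM_{(m+1)\fu}$ with $\rho_\kappa\tilde s=s^q$.

iii) If $c$ is not minimal, $\kappa=2$ and $\rho_1s=0$, one can also arrange that $\rho_1\tilde s=0$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{ext}]
Since $\chi(c\cdot\fu)=0$, a section of a power of $\cD_c$ defines a function on $\Ext^1(G,G_\kappa)$ that is invariant under scaling, hence constant. So its restriction to the extensions \eqref{Z} is the pull-back of its image under $\rho_\kappa$.

Take $\tilde s$ as in Proposition~\ref{power}. The iterated splitting sends it to a section $s'\in H_{m+1}$. At the generic point of $Z_\kappa$ we have $\tilde s=s^q$. By compatibility $s'=s$ there, that is, $\rho_\kappa s'=s$. If $\tilde s$ vanishes on $Z_1$, so does $s'$.
\end{proof}

\subsection{Proof of Proposition~\ref{split}}

Let $I$ be the set of triples of positive integers with sum $d$. Its cardinality is the arithmetic genus $g$ of a curve of degree $d$, and $\dim S_d=g+3d$. The space $N^\circ$ is open in the relative Picard space of the universal curve. Its relative cotangent bundle is the pull-back of the Hodge bundle $\cO(1)^{g}$. Hence $\omega_N^{-1}=\pi^*\cO(3d)$ on $N^\circ$, and so on $N$.

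Let $X\subset C$ consist of the three vertices and $d-1$ further points on each side. For $x\in X$, let $\ell_x\in S_d^*$ be evaluation at $x$. For $n\in I$, let $a_n\in S_d^*$ be the coefficient of the monomial $z^n$. A form of degree $d$ that vanishes on $X$ vanishes on $C$, so the $\ell_x$ and the $a_n$ are coordinates on $S_d$. Put
$$\tau=\pi^*\prod_{x\in X}\ell_x\in\rH^0(N,\omega_N^{-1}).$$
The section $\tau^{p-1}$ defines a $p^{-1}$-linear endomorphism $T$ of $\cO_N$. If $\eta=\tau^{-1}$ and $\mathsf C$ is the Cartier operator on top forms, then $T(\phi)=\mathsf C(\phi\eta)/\eta$.

\medskip\noindent\emph{The map $T$ is a splitting.} In the chart $\ell_{x_0}=1$ we have, after scaling $\tau$,
$$\eta=\eta_0\wedge\bigwedge_{n\in I}\omega_n,\qquad \eta_0=\bigwedge_{x\ne x_0}\frac{d\ell_x}{\ell_x}\wedge\bigwedge_{n\in I}da_n .$$
Here the $\omega_n$ are the invariant relative forms on the Jacobians given by the usual residue basis of differentials on the curve $f=0$. The relative Cartier operator multiplies $\bigwedge\omega_n$ by the Hasse--Witt determinant
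$$h=\det\bigl(\text{coefficient of }z^{pn-n'}\text{ in }f^{p-1}\bigr)_{n,n'\in I}.$$
Thus $\mathsf C(\eta)=\mathsf C(h\eta_0)\wedge\bigwedge\omega_n$. The form $h\eta_0$ is $h\prod a_n$ times the logarithmic volume form, and $\mathsf C$ keeps only the monomials of $h\prod a_n$ that are $p$-th powers. Since $h$ has degree $g(p-1)$, the only candidate is $\prod a_n^p$. So $T(1)=1$ if $\prod a_n^{p-1}$ has coefficient $1$ in $h$.

This coefficient was studied by Adolphson and Sperber \cite{AS}; here is the computation. A contribution to it consists of a permutation $w$ of $I$ and a matrix of non-negative integers $(k_{nn'})$, with row and column sums $p-1$, such that $w(n)+\sum_{n'}k_{nn'}n'=pn$. By convexity,
$$|w(n)|^2+\sum_{n'}k_{nn'}|n'|^2\ge p|n|^2 .$$
The two sides have the same sum over $n$, so equality holds for each $n$. By strict convexity $w$ is the identity and the matrix is diagonal. This single contribution equals $1$.

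\medskip\noindent\emph{Compatibility.} We use the multiplicity criterion of Lakshmibai, Mehta and Parameswaran \cite{LMP}. The section $\pi^*\ell_x$ is the determinant at $x$ of a presentation matrix. At an extension \eqref{Z} it therefore vanishes to order at least
$$\dim\Tor_1(\widetilde G,k_x)\ge\dim\Tor_1(G_\kappa,k_x)=\dim G_\kappa/I_xG_\kappa=\#\nu_\kappa^{-1}(x).$$
The inequality holds because $\Tor_2(G,k_x)=0$. Summing over $X$, we find that $\tau$ vanishes along $Z_\kappa$ to order at least $e(d-1)+(e+1)=de+1$. The same bound holds if $m=0$.

By \eqref{codim}, this is the number of generators of the maximal ideal $\mathfrak m$ of the \'etale local ring at the generic point of $Z_\kappa$. Hence
$$\tau^{p-1}\mathfrak m\subset\mathfrak m^{(de+1)(p-1)+1}\subset\mathfrak m^{[p]},$$
and $T(\mathfrak m)\subset\mathfrak m$. \qed

\subsection{A quiver model}

In the rest of this section we use the standard triad twisted by $\cO(-j)$. Its modules are the complexes
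$$W=[V_0\ot\cO(j-1)\to V_1\ot\cO(j)\to V_2\ot\cO(j+1)].$$
The sheaves $G_\kappa$ are modules, because $\rH^0(G_\kappa(-1))=0$ by Lemma~\ref{chain} and $\Omega^1\subset\cO(-1)^3$. By \ref{quiv}, every good bundle is the cone of a map $P\to P'$.

Let $B_m$ be the graded ring of semi-invariants of $Q$ for the dimension vector of $G_\kappa^m$, with weights the multiples of the weight of $\cD_c$. By Theorem~\ref{DW} and Lemmas~\ref{good} and \ref{chain}, its part of degree $n$ is spanned by functions $\theta_\varphi$ such that the cone of $\varphi$ is good of class $nc$ and $\theta_\varphi(G_\kappa)\ne0$.

Let $Y_m$ be the scheme of modules of class $m\fu$ that are semistable in the sense of King \cite{Kin} for this weight. Its points are the modules $W$ of class $m\fu$ such that $F\ot W$ is acyclic for some good $F$. Over $\CC$ such schemes parametrize Bridgeland semistable objects, whose smoothness was studied by Li and Zhao \cite{LZ}. We give a direct argument, valid over $k$.

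\begin{lemma}\label{steiner}
Let $W$ be a module of any class, and let $F$ be a good bundle with $F\ot W$ acyclic. Then $F\ot W$ is isomorphic to a complex $\cO(-2)^x\to\cO(-1)^y$ in degrees $-1,0$.
\end{lemma}

\begin{proof}
The acyclic objects form the category generated by $\cO(-2)$ and $\cO(-1)$, which is the derived category of a Kronecker quiver. So $F\ot W=\bigoplus_iE_i[i]$, with $E_i=[\cO(-2)^{x_i}\to\cO(-1)^{y_i}]$ in degrees $-1,0$. Here $x_i=h^{1-i}(F\ot W(-1))$ and $y_i=h^{-i}(F\ot W(1))$. Since $F$ is good, $x_i=0$ unless $i\in\{0,1\}$, and $y_i=0$ unless $i\in\{-1,0,1\}$. The sheaf $E_{-1}=\cO(-1)^{y_{-1}}$ is a quotient of $V_2\ot F(j+1)$, so it vanishes by semistability.

As $\cH^{-2}(W)=0$, the object $E_1$ is a sheaf. Put $K=\cH^{-1}(W)$, so that $F\ot K=E_1\oplus\cH^{-1}(E_0)$. The first summand is a quotient of $\cO(-1)^{y_1}$, the second lies in $\cO(-2)^{x_0}$, and $\Hom(F,F(-1))=0$. Hence $E_1$ is stable under the action of $\cEnd F$. So $E_1=F\ot K_1$ for a subsheaf $K_1\subset K\subset V_0\ot\cO(j-1)$.

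Refine the slope Harder--Narasimhan filtration of $K_1$ to one with stable factors. Their slopes $\mu'$ satisfy $-1-\mu\le\mu'\le j-1$, and $\Pi$ is increasing on $[-1,\infty)$. Thus
$$\Pi(\mu+\mu')-\Delta-\Delta'\le\Pi(\mu+j-1)-\Delta<0 .$$
Since $\chi(F\ot K_1)=0$, formula \eqref{RR} forces $K_1=0$.
\end{proof}

In particular $\cH^1(W)=0$, and
\begin{equation}\label{bounds}
F\ot\cH^{-1}(W)\subset\cO(-2)^x,\qquad \cO(-1)^y\twoheadrightarrow F\ot\cH^0(W).
\end{equation}

\begin{lemma}\label{Y}
The scheme $Y_m$ is smooth. Outside a closed subset of codimension at least $2$, its points are semistable sheaves.
\end{lemma}

\begin{proof}
Let $W\in Y_m$, and choose $F$ as in Lemma~\ref{steiner}. Put $K=\cH^{-1}(W)$ and $J=\cH^0(W)$. On a general line $l$, let $f_-$ and $f_+$ be the least and greatest degrees of the summands of $F$. By \eqref{bounds}, the degrees of $K|_l$ are at most $-2-f_+$, and those of $J|_l/\text{torsion}$ are at least $-1-f_-$. The degrees of $\mathcal Q=\cEnd F/\cO$ on $l$ are at most $f_+-f_-$. For $n=2,3$ we deduce
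$$\Ext^{-1}(W,W(-n)\ot\mathcal Q)=\Hom(J,K(-n)\ot\mathcal Q)=0 .$$
So $\Hom(W,W(-n))$ injects into $\Hom(F\ot W,F\ot W(-n))$, which vanishes by Lemma~\ref{steiner}. By Serre duality, $\Ext^2(W,W)=\Ext^2(W,W(-1))=0$. In particular $Y_m$ is smooth.

Let $W$ now be a general point of a component of the locus $K\ne0$. The sheaves $K$ and $J$ have the same positive rank. By \ref{stacks}(c), the tangent space of $Y_m$ surjects onto $\Hom(K|_l,J|_l/\text{torsion})$, which has dimension at least $2$ by the degree bounds. Vectors tangent to the component map to zero, because the differentials of $W$ at a general point of $l$ have locally constant rank along it. So the component has codimension at least $2$.

If $K=0$, then $W$ is a sheaf with $F\ot W$ acyclic, so it is pure and semistable.
\end{proof}

\begin{lemma}\label{stable}
If $c$ is not minimal, then $G_\kappa$ is stable as a module.
\end{lemma}

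\begin{proof}
Let $W\subset G_\kappa$ be a proper non-zero submodule with $\chi(c\cdot W)=0$, and let $W'$ be the quotient. Choose a good $F$ with $F\ot G_\kappa$ acyclic. Determinants are multiplicative, so Lemma~\ref{steiner} applies to $W$ and $W'$. Hence $W$ is a sheaf, and there is an exact sequence
$$0\to\cH^{-1}(W')\to W\to G_\kappa\to\cH^0(W')\to0 .$$
If $W$ had rank zero, the torsion-free sheaf $\cH^{-1}(W')$ would vanish, contradicting the stability of the sheaf $G_\kappa$. So $W$ has positive rank.

By \ref{stacks}(c) and Lemma~\ref{chain}, there is a semistable bundle $F_0$ of slope $\mu$ and discriminant less than $\Delta$, with $F_0\ot G_\kappa$ acyclic. Then $\chi(F_0\ot W)>0$ by \eqref{RR}. On the other hand,
$$\rH^0(F_0\ot W)=\Hom(F_0^\vee,\cH^{-1}(W')),\qquad \rH^2(F_0\ot W)^*=\Hom(W,F_0^\vee(-3)).$$
By \eqref{bounds}, a non-zero element of either group would give a non-zero map $F\to F_0(-2)$ or $F_0\to F(-2)$. So both groups vanish, a contradiction.
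\end{proof}

\subsection{Proof of Proposition~\ref{power}}

By Lemma~\ref{Y}, $s$ defines a semi-invariant regular function on $Y_m$. Let $\overline B$ be the ring of restrictions of $B_m$ to $Y_m$. The scheme $Y_m$ is closed in the semistable locus of the representation space of $Q$. Apply geometric reductivity \cite[Appendix 1.C]{MFK} on finitely many affine open sets defined by elements of $B_m$. It shows that some $s^q$ is a section of $\cO(q)$ on $\Proj\overline B$. In large degree all such sections lie in $\overline B$. After increasing $q$ we therefore have $s^q=\sum\lambda_i\theta_{\varphi_i}$, where the $\varphi_i$ have good cones and $\theta_{\varphi_i}(G_\kappa)\ne0$. (For $m=0$ this is trivial.) This proves (i).

The elements of degree $q$ of $B_{m+1}$ are combinations of sections $\sigma(F,\cdot)$, so they define sections on all of $\fM_{(m+1)\fu}$. Up to sign, $\tilde s=\sum\lambda_i\theta_{\varphi_i}/\theta_{\varphi_i}(G_\kappa)\in B_{m+1}$ satisfies (ii).

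For (iii), let $\overline Z_\kappa\subset\Proj B_{m+1}$ be the image of $Y_m$ under $W\mapsto W\oplus G_\kappa$. It is closed, because $Y_m$ has a projective quotient. The points of $\Proj B_{m+1}$ are determined by their Jordan--H\"older factors \cite{Kin}, and $G_1,G_2$ are distinct stable modules by Lemma~\ref{stable}. So $\overline Z_1\cap\overline Z_2$ consists of the points $W\oplus G_1\oplus G_2$ with $W\in Y_{m-1}$, and it is empty if $m=0$.

Since $\rho_1\rho_2\tilde s=(\rho_1s)^q=0$ and sheaves are dense in $Y_{m-1}$, the element $\tilde s$ vanishes on this intersection. By the Nullstellensatz, $\tilde s^{q'}=s_1+s_2$ for some power $q'$ of $p$, with $s_\kappa\in B_{m+1}$ homogeneous and zero on $\overline Z_\kappa$. Then $\rho_1s_1=0$ and $\rho_2s_1=s^{qq'}$. \qed

\section{Injectivity of the morphism $\SD_{c,u}$}\label{s5}

\begin{prop}\label{inj}
The morphism $\SD_{c,m\fu}$ is injective for all $m$.
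\end{prop}

We now use the standard triad itself. Every semistable sheaf $F$ of slope $\mu$ is a module $V_F$, since $-3<\mu+\mu(P_i)<0$. Let $\alpha$ be the dimension vector of $c$.

By Lemma~\ref{chain} and \ref{quiv}, $G_\kappa$ is the cone of a map $P_0^{e-b}\oplus P_1^b\to P_2^{e+b}$. We lift it to a matrix of paths $\gamma_\kappa$ and put $\theta_\kappa=\theta_{\gamma_\kappa}$. Let $\Phi_m$ be the non-empty open set of matrices of paths
$$\varphi:(P_0^{e-b}\oplus P_1^b)^m\to(P_2^{e+b})^m$$
whose cone $G_\varphi$ is a semistable sheaf. By semicontinuity, a general sheaf in $\fM_{m\fu}$ is some $G_\varphi$. So the evaluations $\ev_\varphi$ at the points $G_\varphi$ span $R_m=H_m^*$. Write $\SD$ for the sum of the maps $\SD_{c,m\fu}$ on $R=\bigoplus R_m$, and $t_\kappa$ for the transpose of $\rho_\kappa$. We normalize the trivializations so that
\begin{equation}\label{norm}
\SD(\ev_\varphi)=\theta_\varphi|_{\fM_c},\qquad \SD(t_\kappa\xi)=\theta_\kappa\,\SD(\xi).
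\end{equation}
Then $\ev_\varphi$ depends only on $\varphi$ modulo the relations. Also $t_\kappa\ev_\varphi=\ev_{\varphi\oplus\gamma_\kappa}$, up to a sign which we suppress.

Let $A=k[\Rep(Q,\alpha)][\theta_\kappa^{-1}]$. The relations define a map $\mathrm{rel}:\Rep(Q,\alpha)\to L=\Hom(V_0,V_2)^6$. Let $U_\kappa\subset\mathrm{Spec}\,A$ be its zero scheme. By Lemma~\ref{chain} it contains the general semistable sheaf of class $c$. The proposition follows from three lemmas.

\begin{lemma}\label{U}
The scheme $U_\kappa$ is a normal complete intersection of codimension $\dim L$, in which the semistable sheaves are dense. Every section of $\cD_{m\fu}$ on $\fM_c$ extends to a semi-invariant regular function on $U_\kappa$.
\end{lemma}

\begin{lemma}\label{bar}
Every semi-invariant on $U_\kappa$ lifts to a semi-invariant in $A$ of the same weight. Every semi-invariant in $A$ that vanishes on $U_\kappa$ has the form $f(V,\mathrm{rel}(V))-f(V,0)$, where $f\in A\ot k[L]$ is a semi-invariant of the same weight.
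\end{lemma}

\begin{lemma}\label{rel}
If $\varphi_i\in\Phi_m$ and $\sum\lambda_i\theta_{\varphi_i}=0$ on all of $\Rep(Q,\alpha)$, then $\sum\lambda_i\ev_{\varphi_i}=0$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{inj}]
Let $\xi=\sum\lambda_i\ev_{\varphi_i}$ lie in the kernel. By Lemma~\ref{U}, $\sum\lambda_i\theta_{\varphi_i}$ vanishes on $U_1$. By Lemma~\ref{bar} there are an integer $n$ and a polynomial semi-invariant $f$ on $\Rep(Q,\alpha)\times L$ with
$$\theta_1^n\sum\lambda_i\theta_{\varphi_i}=f(V,\mathrm{rel}(V))-f(V,0).$$
The space $\Rep(Q,\alpha)\times L$ is the representation space of the quiver obtained from $Q$ by adding six arrows $0\to2$. By Theorem~\ref{DW}, $f$ is a combination of determinants $\theta_\psi$ of general matrices $\psi$ for this quiver.

Substitute in $\psi$ either the relations or zero for the new arrows. This gives $\psi',\psi''\in\Phi_{m+n}$ that agree modulo the relations. By Lemma~\ref{rel}, $t_1^n\xi$ is a combination of the differences $\ev_{\psi'}-\ev_{\psi''}$, which are zero. Since $t_1$ is injective by Proposition~\ref{ext}(i), we get $\xi=0$.
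\end{proof}

\begin{proof}[Proof of Lemma~\ref{U}]
\emph{The points of $U_\kappa$.} Let $E\in U_\kappa$. The complex $\nu_\kappa^*E\ot\cL$ is acyclic. Since $\Gamma$ is a curve, its cohomology sheaves are acyclic too. The same holds for its Serre dual. The last terms of these two complexes are sums of copies of $\cL(1)$ and of $\omega_\Gamma\ot\cL^{-1}(1)$. These line bundles have non-negative degree on each component, so they are globally generated. Hence both complexes have $\cH^1=0$.

The differentials of $E$ thus have maximal rank along a line, and so outside a finite set. It follows that $\cH^{-1}(E)=0$, that $J=\cH^0(E)$ is torsion-free, and that $\mathcal T=\cH^1(E)$ has finite length $t$. The sheaf $J$ is slope-semistable. Indeed, a saturated subsheaf $J'$ of slope greater than $\mu$ would have $\chi(J'\ot G_\kappa)>0$, and would give a section of $J\ot G_\kappa=E\ot G_\kappa$.

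\emph{Dimension.} The stack of the sheaves $J$ is smooth of dimension $-\chi(c,c)-2rt$. The stack of the sheaves $\mathcal T$ has dimension $t$, since pairs of commuting matrices of size $t$ form a variety of dimension $t^2+t$ \cite{MT}. The object $E$ is determined by $J$, $\mathcal T$ and a class $\epsilon\in\Ext^2(\mathcal T,J)$. Its automorphisms acting trivially on $J$ and $\mathcal T$ form the group $\Ext^1(\mathcal T,J)$. As $\dim\Ext^2(\mathcal T,J)-\dim\Ext^1(\mathcal T,J)=rt$, the stratum of $[U_\kappa/\GL(\alpha)]$ with given $t$ has dimension at most
$$-\chi(c,c)-(r-1)t .$$
The expected dimension is $-\chi(c,c)$. So $U_\kappa$ is a complete intersection, and the stratum $t=0$, which is smooth, is dense.

A divisor outside this stratum can occur only if $r=2$ and $t=1$. By the same count, its general point has $\epsilon\ne0$ and $J$ locally free at the support of $\mathcal T$. A map $E\to E(-3)$ is then zero on $J$, and hence on $\mathcal T$ because $\epsilon\neq0$. So it comes from $\Ext^1(\mathcal T,J(-3))=0$. Thus $\Ext^2(E,E)=0$. Therefore $U_\kappa$ is smooth in codimension one, and it is normal by Serre's criterion.

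\emph{Density.} Suppose that the general sheaf of some component has Harder--Narasimhan factors $F_1,\dots,F_s$ with $s>1$. They all have slope $\mu$, so $\chi(F_i,F_{i'})\le0$ for $i<i'$. By \ref{stacks}(b) these numbers are all zero. Then $\Delta(F_1)+\Delta(F_2)=1$, so $\Delta(F_1)<1/2$ and $\chi(F_1,c)=\chi(F_1,F_1)>0$. This is impossible, because $\Hom(F_1,F)=\Ext^2(F_1,F)=0$ for $F\in\fM_c$.

\emph{Extension.} Let $E$ be the universal complex over the local ring of a prime divisor of $U_\kappa$. The cokernel of its first differential is flat with torsion-free fibres. So is the subsheaf $F=\cH^0(E)$, because the quotient is flat. The special fibre of $F$ is slope-semistable, and $\cH^1(E)$ has finite length.

Langton's algorithm \cite[Theorem 2.B.1]{HL} turns $F$ into a family of semistable sheaves. It proceeds by finitely many elementary modifications along quotients of the special fibre, and here these quotients have slope $\mu$. Such quotients, and sheaves of finite length, are orthogonal to $\fu$. Hence $E$ and the final semistable family define the same lattice in the generic fibre of $\cD_{m\fu}$. A section on $\fM_c$ therefore has no pole along the divisor, and it extends by normality.
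\end{proof}

\begin{proof}[Proof of Lemma~\ref{bar}]
Let $S=k[L]$, with augmentation ideal $S_+$, act on $A$ through $\mathrm{rel}$. By Lemma~\ref{U}, $\Tor_i^S(A,k)=0$ for $i>0$. So the bar complex
$$\cdots\to A\ot S_+\ot S_+\to A\ot S_+\to A$$
is an equivariant resolution of $k[U_\kappa]$. Filter it by the total degree in the factors $S_+$. The graded piece of degree $n$ has homology $A\ot\Tor^S(k,k)_n$, which vanishes for $n>\dim L$. So the subcomplex of degree at most $\dim L$ is a \emph{finite} resolution of $k[U_\kappa]$.

The coordinate ring of the representation space of any quiver has a good filtration \cite{Don}. Its twists by characters therefore have no higher $\GL(\alpha)$-cohomology \cite[II.4.13]{Jan}. The terms of our resolution are direct summands of direct limits of such twists. As the resolution is finite, it stays exact when we take semi-invariants of a given weight. Exactness at $k[U_\kappa]$ and at $A$ gives the two assertions.
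\end{proof}

\begin{proof}[Proof of Lemma~\ref{rel}]
Let $s\in H_m$. It suffices to show that $\varphi\mapsto\ev_\varphi(s)$ is a linear combination of the functions $\varphi\mapsto\theta_\varphi(V)$ with $V\in\Rep(Q,\alpha)$.

A general $\varphi\in\Phi_m$ is the minimal projective resolution of a representation $V'_\varphi$ of $Q$, of dimension vector $\beta=m(e-b,\,3e-2b,\,8e-7b)$. Conversely, a general $V'\in\Rep(Q,\beta)$ has $(V'_0)^3\to V'_1$ injective and $(V'_1)^3\to V'_2$ surjective, so it arises in this way. The representation $V'_\varphi$ determines $\varphi$ up to isomorphism, and hence determines $G_\varphi$. Moreover $\delta(V'_\varphi,V)$ equals $\theta_\varphi(V)$ up to a factor that depends on $V$ only through its dimension vector.

Fix a general $F_0\in\fM_c$, and define a rational function on $\Rep(Q,\beta)$ by
$$\hat s(V'_\varphi)=\delta(V'_\varphi,V_{F_0})\,\frac{s(G_\varphi)}{\sigma(F_0,G_\varphi)} .$$
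It is a semi-invariant of the same weight as $\delta(\cdot,V_{F_0})$. For $F\in\fM_{qc}$, the ratio $\sigma(F,G_\varphi)/\sigma(F_0,G_\varphi)^q$ is a constant multiple of $\delta(V'_\varphi,V_F)/\delta(V'_\varphi,V_{F_0})^q$. By Proposition~\ref{power}(i), $\hat s^q$ is therefore a combination of the polynomials $\delta(\cdot,V_F)$. So $\hat s$ is itself a polynomial. Theorem~\ref{DW}(ii) gives $\hat s=\sum\lambda'_i\,\delta(\cdot,V^{(i)})$ with $V^{(i)}\in\Rep(Q,\alpha)$. Then $\ev_\varphi(s)=\sum\lambda'_i\,\theta_\varphi(V^{(i)})$ for general $\varphi$, and hence on all of $\Phi_m$.
\end{proof}

\section{Surjectivity, and proof of Theorem~\ref{main}}\label{s6}

\begin{prop}\label{surj}
The morphism $\SD_{c,m\fu}$ is surjective for all $m$.
\end{prop}

\subsection{The case where $c$ is not minimal}

By Proposition~\ref{ext}, $t_1$ is injective on $R$ and $t_2$ is injective on $R/t_1R$. Let $s\in\rH^0(\fM_c,\cD_{m\fu})$. By Lemmas~\ref{U} and \ref{bar} and Theorem~\ref{DW}, there are $n\ge0$ and $\xi_1,\xi_2\in R_{m+n}$ with $\theta_\kappa^ns=\SD(\xi_\kappa)$. Proposition~\ref{inj} and \eqref{norm} give $t_2^n\xi_1=t_1^n\xi_2$.

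If $n>0$, it follows that $\xi_1\in t_1R$. Cancelling $t_1$ and repeating, we find $\xi_1=t_1^n\xi$ with $\xi\in R_m$. Since $\fM_c$ is integral and $\theta_1\ne0$, we conclude that $s=\SD(\xi)$.

\subsection{The case where $c$ is minimal}

The image of $\SD_{c,m\fu}$ contains $\theta_1^m\ne0$. So we may assume $h^0(\fM_c,\cD_{m\fu})\ge2$. We follow Dr\'ezet's description of moduli spaces of height zero by Kronecker modules \cite{Dre}.

Over $\CC$, every exceptional bundle is the first member of a triad and the last member of a triad, and all triads arise from $(\cO(-2),\cO(-1),\cO)$ by mutations \cite{GR}. The same mutations over $k$ give full exceptional collections with the same classes. These are again triads of stable bundles, as we now check. By Serre duality, the restriction of an exceptional object to any smooth cubic has only scalar endomorphisms. As its rank is non-zero, this restriction is a shift of a stable bundle, and hence so is the object. For $i<i'$ we have $R\Hom(P_i,P_{i'}(-3))=0$. So $R\Hom(P_i,P_{i'})$ can be computed on the cubic, where it lies in degree $0$ because the slopes increase.

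If $c$ were a multiple of the class of an exceptional bundle, $\fM_c$ would have an open point and $h^0\le1$. So it is not. We use the existence theorem of \cite{DLP,Dre}, which applies over $k$ by \ref{stacks}(a). It attaches to $\mu$ an exceptional bundle $E$, with $\zeta=|\mu-\mu(E)|<3/2$ and $\Pi(-\zeta)-\Delta(E)>1/2$. A class of slope $\mu$ that is not a multiple of an exceptional class contains a semistable sheaf if and only if its discriminant is at least $\Pi(-\zeta)-\Delta(E)$. As $c$ is minimal, we have $\zeta>0$ and
$$\Delta=\Pi(-\zeta)-\Delta(E)>1/2 .$$

If $\mu<\mu(E)$, choose a triad with $P_2=E^\vee$. If $\mu>\mu(E)$, choose one with $P_0=E^\vee(-3)$. This end member is orthogonal to $c$ by \eqref{RR}. If another member $P_i$ differs from it in slope by $\zeta'>0$, then
$$\Pi(-\zeta')=\Delta(E)+\Delta(P_i)<\Delta(E)+\tfrac12<\Pi(-\zeta),$$
so $\zeta<\zeta'<3-\zeta$. Hence $-3<\mu+\mu(P_i)<0$ for all $i$.

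These inequalities have two consequences. First, $\mu(\Sigma_0)<\mu<\mu(\Sigma_2)$. Lemma~\ref{chain} applies to the rigid bundles $\Sigma_0$ and $\Sigma_2$, and shows by \ref{quiv} that $G_1^m$ is the cone of a map $P\to P'$ for this triad. The cone of a general map $\varphi:P\to P'$ is thus a semistable sheaf of class $m\fu$.

Second, every $F\in\fM_c$ is a module, with $V_2=0$ or $V_0=0$. So $\fM_c$ is open in the stack of representations of a Kronecker quiver without relations.

Suppose that its complement contained a divisor. The equation of this divisor would be a semi-invariant of non-zero weight without zeros on $\fM_c$. The characters trivial on scalars form a group of rank at most one, so $\cD_{m\fu}$ would be torsion and $h^0\le1$. The complement therefore has codimension at least $2$, and the sections of $\cD_{m\fu}$ are polynomial semi-invariants. By Theorem~\ref{DW} they are spanned by the $\theta_\varphi$ with $\varphi$ general, and these lie in the image of $\SD_{c,m\fu}$. This proves Proposition~\ref{surj}. \qed

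\medskip
Theorem~\ref{main} follows from Propositions~\ref{red}, \ref{easy}, \ref{inj} and \ref{surj}.

\begin{proof}[Proof of Corollary~\ref{cor}]
The first two assertions restate the theorem, since the stacks are reduced. If $d\le2$, a semistable sheaf of class $(0,d,0)$ has no sections, because the structure sheaf of a line or conic has $\chi=1$. So $\Theta$ is trivial and $\cD_c\simeq\Theta\ot\pi^*\cO(n)$. The proof of Proposition~\ref{easy} gives $\rH^0(\fM_u,\cD_c)=\mathrm{Sym}^n(S_d^*)$, whose dual is the $n$-th divided power of $S_d$.
\end{proof}

\end{document}
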